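\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title{Sharp Exponents for Specified Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M\subset\{0,\ldots,n\}$, and let $\cA,\cB$ be families on $n$ points all of whose cross intersection sizes lie in $M$. We prove that, for every nonempty $M$, the maximum of $|\cA||\cB|$ is within a factor polynomial in $n$ of
$$\max_{[a,b]\subset M}\ \binom{n}{b-a}\sum_{i\ge b}\binom ni .$$
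If $M$ has no more than $l\le n/2$ consecutive elements, our bound is $(n+1)^2\,2^n\binom{n}{l-1}$. This replaces the two bounds of Mubayi and R\"odl by one with the optimal exponent. It proves their conjectured asymptotic Eventown bound $2^{n/2+o(n)}$ whenever $l=o(n)$; for linear $l$ that conjecture remains open.

Our second result settles their conjectures on a single forbidden size. If $t\le n/2$ and no two members of $\cA$ have exactly $t$ common points, then
$$|\cA|\le n^{O(1)}\max\left\{\binom nt,\binom{n}{\lfloor (n-t)/2\rfloor}\right\}.$$
Only the polynomial factor can be improved, so this determines the best constant in the Frankl--R\"odl theorem. The proofs use no information about primes.
\end{abstract}

\section{Introduction}

We write $[a,b]$ for the set of integers from $a$ to $b$, put $[n]=[0,n]$, and fix a set $V$ of size $n\ge1$. For $M\subset[n]$, a pair $(\cA,\cB)$ of subfamilies of $2^V$ is \emph{$M$-intersecting} if $|A\cap B|\in M$ whenever $A\in\cA$ and $B\in\cB$. A single family $\cA$ is $M$-intersecting if $(\cA,\cA)$ is. The binary entropy function is denoted by $H$. The basic result on this subject is the following solution to a problem of Erd\H os.

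\begin{theorem}\label{fr} {\bf (Frankl--R\"odl \cite{FR})}
Given $0<\eta<1/4$, there is an $\eps>0$ such that, for large $n$ and $\eta n<t<(1/2-\eta)n$, every $([n]\setminus\{t\})$-intersecting family has fewer than $(2-\eps)^n$ members.
\end{theorem}

For $t=\lfloor n/4\rfloor$ the bound in \cite{FR} is $1.99^n$. Keevash and Long \cite{KL} and Kupavskii, Sagdeev and Zakharov \cite{KSZ} found other proofs of results of this type, and Dodos and Karamanlis \cite{DK} extended the version for pairs to biased measures. All of these arguments lose a constant factor in the exponent.

Let $P(n,M)$ be the maximum of $|\cA||\cB|$ over $M$-intersecting pairs. Sharp results on $P(n,M)$ are known when $M$ is small or very structured. Sgall \cite{Sg} treated initial intervals and sets that lie in a bounded number of residue classes. Keevash and Sudakov \cite{KS} gave an exact bound for sets $M$ of fixed size and large $n$.

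Here we determine $P(n,M)$ up to a polynomial factor for all $M$. We then do the same for the one-family problem of Theorem \ref{fr}.

\subsection{Forbidding arbitrary sets}

A \emph{run} of a finite set of integers is a maximal interval contained in it. Let $l(M)$ be the largest size of a run of $M$. Mubayi and R\"odl showed that short runs alone force $P(n,M)$ to be small.

\begin{theorem}\label{mr} {\bf (Mubayi--R\"odl \cite{MR})}
If $l(M)=l$ and $n$ is large, then
$$P(n,M)<\min\left\{2.631^n\,10^{4l+10},\ 2^{n+2l\log^2n}\right\}.$$
\end{theorem}

Our first result says that, up to a polynomial factor, nothing is gained by using more than one run of $M$. Write $\binom n{\ge b}=\sum_{i\ge b}\binom ni$ and define
$$\Phi(n,M)=\max_{[a,b]\subset M}\binom n{b-a}\binom n{\ge b},$$
where the maximum is over all nonempty intervals contained in $M$.

\begin{theorem}\label{main}
For every nonempty $M\subset[n]$,
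\begin{equation}\label{general}
(n+1)^{-2}\,\Phi(n,M)\le P(n,M)\le 2(n+1)^4\,\Phi(n,M).
\end{equation}
Moreover, if $l(M)=l\le n/2+1$, then
\begin{equation}\label{runs}
P(n,M)\le (n+1)\,2^{n+nH((l-1)/n)}\le (n+1)^2\,2^n\binom n{l-1}.
\end{equation}
\end{theorem}

{\bf Remarks.}

1) For every $l$, the last bound in (\ref{runs}) is best possible apart from the factor $(n+1)^2$. To see this, take $\cA=2^V$ and let $\cB$ consist of the sets of size less than $l$. The bound is exponentially smaller than $4^n$ whenever $l<(1/2-\eta)n$, while Theorem \ref{mr} is already trivial at $l=n/20$.

2) For $M=[n]\setminus\{\lfloor n/4\rfloor\}$, (\ref{general}) gives $P(n,M)^{1/n}\to 4^{H(3/8)}=3.755\ldots$.

\begin{corollary}\label{cor}
If $l(M)=l\le n/2+1$ and $\cA\subset2^V$ is a nonempty $M$-intersecting family, then
$$|\cA|\le\sqrt{n+1}\;2^{(1+H((l-1)/n))\,n/2}.$$
\end{corollary}

{\bf Remarks.}

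1) When $l=n/10^4$ and $n$ is large, this is less than $1.415^n$. The corresponding bound in \cite{MR} is $1.63^n$.

2) The Eventown theorem \cite{B,G} gives $|\cA|\le 2^{n/2}$ when $M$ is the set of even numbers. Mubayi and R\"odl conjectured that $|\cA|\le2^{n/2+o(n)}$ whenever $l<n/10$, and proved this for $l=o(n/\log^2n)$. Corollary \ref{cor} proves it for all $l=o(n)$. We do not settle the conjecture for linear $l$: at $l=n/10$ we obtain only $1.664^n$. Since (\ref{runs}) is sharp, a better exponent cannot follow from a bound for pairs.

\subsection{One forbidden size}

Call $\cA$ \emph{$t$-avoiding} if no two distinct members of $\cA$ have exactly $t$ common points. There are two obvious ways to achieve this, and they can be combined: take all sets of size less than $t$, together with a largest family whose pairwise intersections all exceed $t$. The latter was determined by Katona \cite{Kat}, and it contains all sets of size greater than $(n+t)/2$. Denote the union by $\cA^*(n,t)$.

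\begin{theorem}\label{ff} {\bf (Frankl--F\"uredi \cite{FF})}
If $t$ is fixed and $n>n_0(t)$, then no $([n]\setminus\{t\})$-intersecting family is larger than $\cA^*(n,t)$.
\end{theorem}

Mubayi and R\"odl \cite{MR} conjectured that this construction still has the right exponent when $t$ is linear in $n$. Specifically, they conjectured the bound $\binom n{(n+t)/2}2^{o(n)}$ for $t<n/3$, and the bound $\binom nt2^{o(n)}$ for $n/3\le t<(1/2-\eps)n$. They proved the first bound for $\eps n<t<n/5$ under the stronger hypothesis that every size in $(t,t+n^{0.525})$ is forbidden. We prove both conjectures, with a polynomial in place of $2^{o(n)}$.

\begin{theorem}\label{single}
Let $0\le t\le n/2$ and let $\cA\subset2^V$ be $t$-avoiding. Then
$$|\cA|\le(n+1)^{53}\max\left\{\binom nt,\ \binom n{\lfloor(n-t)/2\rfloor}\right\}.$$
\end{theorem}

{\bf Remark.} The maximum on the right is at most $n|\cA^*(n,t)|$. So if $t/n\to\tau\le1/2$, the largest $t$-avoiding family has size $2^{cn+o(n)}$, where $c=\max\{H(\tau),H((1-\tau)/2)\}$. In Erd\H os's original case $\tau=1/4$, the correct base is $1.9378\ldots$. We have made no attempt to reduce the exponent $53$.
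\medskip

The interval of length $n^{0.525}$ in \cite{MR} is there to supply a prime for the Frankl--Wilson theorem \cite{FW}. That theorem bounds a $t$-avoiding family of $k$-sets by $\binom n{k-t-1}$ when $k>2t$ and $k-t$ is a prime power. Without the prime power condition, the bounds of \cite{KSZ} lose a factor of three or four in the exponent of the density; see \cite{AKKR} for a recent account. One step of our proof removes this condition when $t$ is at most the average intersection size of two $k$-sets.

\begin{theorem}\label{uniform}
Let $1\le k\le n/2$ and $0\le t\le k^2/n$. If $\cA\subset\binom Vk$ is $t$-avoiding, then
$$|\cA|\le(n+1)^{5/2}\binom n{k-t}.$$
\end{theorem}

{\bf Remark.} This too is sharp up to a polynomial factor (see \cite{BKR,AKKR}). For $k=n/2$ and $t=n/4$ it gives $1.755^n$ for all large multiples $n$ of four.

\section{Proof of Theorem \ref{main}}

The upper bounds are proved in Section \ref{upper} and the lower bound in Section \ref{lower}. We repeatedly use the standard estimate
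\begin{equation}\label{binom}
\frac{(1+y)^N}{y^j}=2^{NH(j/N)}\le(N+1)\binom Nj
\qquad\hbox{for } y=\frac j{N-j},
\end{equation}
where $0\le j<N$ are integers. For $j=0$, this choice of $y$ means letting $y\to0$.

\subsection{The upper bounds}\label{upper}

As in \cite{FR,MR}, we remove the points of $V$ one at a time. Following Sgall \cite{Sg}, we keep track of the signature $\{|A\cap B|:A\in\cA\}$ of each set $B$. We also use the observation behind his height functions: a signature cannot line up both with another signature and with its shift by one. Instead of giving a signature a single height, however, we weight each of its runs separately and count how often each intersection size occurs. The resulting quadratic expression obeys a recursion that loses nothing in the exponent.
\medskip

{\bf Definitions and Notation.}

Fix real numbers $0<\alpha,\beta\le1$ and $\rho>0$, and put
$$K=\max\left\{(1+\rho)(1+\alpha\rho),\ \frac{(\beta+\rho)(\beta+\alpha\rho)}{\beta}\right\}.$$
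The \emph{weight} of a nonempty interval is
$$w([a,b])=\alpha^b\beta^{-a}.$$
Enlarging an interval cannot increase its weight.

Let $f:\mathbb Z\to[0,\infty)$ have finite support. For $x\in\supp f$, let $I_f(x)$ be the run of $\supp f$ containing $x$. Define
$$Q(f)=\sum_{x\in\supp f}w(I_f(x))\,f(x)^2 .$$

\begin{lemma}\label{two}
Let $f,g:\mathbb Z\to[0,\infty)$ have finite support, and put $h_\eps(x)=f(x)+\rho g(x-\eps)$ for $\eps\in\{0,1\}$. Then
$$Q(h_0)+\rho Q(h_1)\le K\,\bigl(Q(f)+\rho Q(g)\bigr).$$
\end{lemma}

{\bf Proof:} We begin with an inequality for two intervals.
\medskip

{\bf Claim.} Suppose that $I$, $J$, $I\cup J$ and $I\cup(J+1)$ are nonempty intervals. Then
$$\Gamma(I,J):=\bigl(w(I\cup J)+\rho\,w(I\cup(J+1))\bigr)\left(\frac1{w(I)}+\frac\rho{w(J)}\right)\le K.$$

{\bf Proof of Claim.} Put $i=\min I-\min J$ and $j=\max I-\max J$. Then
$$\Gamma(I,J)=\sum_{\eps=0}^1\rho^\eps\left(\alpha^{\max\{0,\eps-j\}}\beta^{\max\{0,i-\eps\}}+\rho\,\alpha^{\max\{j,\eps\}}\beta^{-\min\{i,\eps\}}\right).$$
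If we replace each of $i,j$ by the nearest element of $\{0,1\}$, then no exponent of $\alpha$ or $\beta$ increases, so the sum does not decrease. For $i=0$ and either $j\in\{0,1\}$, the sum equals $(1+\rho)(1+\alpha\rho)$. For $i=1$ and either $j\in\{0,1\}$, it equals $(\beta+\rho)(\beta+\alpha\rho)/\beta$. \qed

For $x\in\supp f$, let $u(x)=1/w(I_f(x))$ and $F(x)=w(I_f(x))f(x)^2$. Let $u$ and $F$ vanish elsewhere. Define $v$ and $G$ from $g$ in the same way. Since $f=\sqrt{uF}$ and $g=\sqrt{vG}$, the Cauchy--Schwarz inequality gives
$$h_\eps(x)^2\le\bigl(u(x)+\rho v(x-\eps)\bigr)\bigl(F(x)+\rho G(x-\eps)\bigr).$$
For $x\in\supp h_\eps$, set
$$c_\eps(x)=\rho^\eps\,w(I_{h_\eps}(x))\bigl(u(x)+\rho v(x-\eps)\bigr).$$
Then $Q(h_0)+\rho Q(h_1)$ is at most
$$\sum_{x\in\supp f}\bigl(c_0(x)+c_1(x)\bigr)F(x)+\rho\sum_{y\in\supp g}\bigl(c_0(y)+c_1(y+1)\bigr)G(y).$$
As $Q(f)=\sum_xF(x)$ and $Q(g)=\sum_yG(y)$, it is enough to bound each coefficient in parentheses by $K$.

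a) Let $x\in\supp f$ and $I=I_f(x)$. If $g$ vanishes at $x-1$ and $x$, then $c_0(x)+c_1(x)\le1+\rho\le K$, because $I\subset I_{h_\eps}(x)$. Otherwise exactly one run $J$ of $\supp g$ meets $\{x-1,x\}$. For each $\eps$, the interval $J+\eps$ contains a point within distance one of $x$. Hence $I\cup(J+\eps)$ is an interval, and it is contained in $I_{h_\eps}(x)$. Also $v(x-\eps)\le1/w(J)$. Therefore $c_0(x)+c_1(x)\le\Gamma(I,J)\le K$.

b) Let $y\in\supp g$ and $J=I_g(y)$. If $f$ vanishes at $y$ and $y+1$, then $c_0(y)+c_1(y+1)\le\rho(1+\rho\alpha/\beta)\le K$, because $J+\eps\subset I_{h_\eps}(y+\eps)$. Otherwise exactly one run $I$ of $\supp f$ meets $\{y,y+1\}$. As before, $I\cup(J+\eps)$ is an interval contained in $I_{h_\eps}(y+\eps)$, and $u(y+\eps)\le1/w(I)$. Therefore $c_0(y)+c_1(y+1)\le\Gamma(I,J)\le K$. \qed

For $\cA\subset2^V$ and $B\subset V$, let
$$f^{\cA}_B(x)=\sum_{A\in\cA:\ |A\cap B|=x}\rho^{|A|}.$$
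The support of this function is the signature of $B$. The next inequality holds for all families, with no condition on intersections.

\begin{proposition}\label{key}
For every $\cA\subset2^V$,
$$\sum_{B\subset V}\rho^{|B|}\,Q(f_B^{\cA})\le K^n\sum_{A\in\cA}\rho^{|A|}.$$
\end{proposition}

{\bf Proof:} We use induction on $n$, starting at $n=0$, where both sides equal $|\cA|\in\{0,1\}$. For $n\ge1$, choose $z\in V$ and let
$$\cA_0=\{A\in\cA:z\notin A\},\qquad \cA_1=\{A\setminus\{z\}:z\in A\in\cA\}.$$
Given $B\subset V\setminus\{z\}$, apply Lemma \ref{two} with $f=f_B^{\cA_0}$ and $g=f_B^{\cA_1}$. Then $h_0=f_B^{\cA}$ and $h_1=f_{B\cup\{z\}}^{\cA}$. Multiply by $\rho^{|B|}$, sum over $B$, and apply the induction hypothesis to $\cA_0$ and $\cA_1$. This bounds the left side by
$$K^n\Bigl(\sum_{A\in\cA_0}\rho^{|A|}+\rho\sum_{A\in\cA_1}\rho^{|A|}\Bigr),$$
which is the right side. \qed

For the rest of Section \ref{upper}, let $(\cA,\cB)$ be an $M$-intersecting pair of nonempty families, and take $\rho=1$. For each $B\in\cB$, the function $f_B=f_B^{\cA}$ is supported in $M$ and has sum $|\cA|$.
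\medskip

{\bf Proof of (\ref{runs}).} Take $\alpha=\beta=y\in(0,1]$, so that $K=2(1+y)$ and $w(I)=y^{|I|-1}$. For $B\in\cB$ we have
$$Q(f_B)\ge y^{l-1}\sum_xf_B(x)^2\ge\frac{y^{l-1}|\cA|^2}{n+1}.$$
Proposition \ref{key} now gives
$$|\cA||\cB|\le(n+1)\,2^n\,\frac{(1+y)^n}{y^{l-1}}.$$
Choose $y=(l-1)/(n-l+1)\le1$ and apply (\ref{binom}). \qed

{\bf Proof of the upper bound in (\ref{general}).} Let $0<y\le1\le\gamma\le1/y$, and take $\alpha=y\gamma$ and $\beta=y$. Then $w([a,b])=y^{b-a}\gamma^b$. Moreover $K=(1+y)(1+\gamma)$, since
$$(1+y)(1+\gamma)-2(1+y\gamma)=(1-y)(\gamma-1)\ge0.$$
Some $x\in M$ is the intersection size of at least $|\cA||\cB|/(n+1)$ pairs. For this $x$, the Cauchy--Schwarz inequality gives $\sum_{B\in\cB}f_B(x)^2\ge|\cA|^2|\cB|/(n+1)^2$. Let $[a,b]$ be the run of $M$ containing $x$, and put $d=b-a$. Every $B\in\cB$ satisfies $Q(f_B)\ge y^d\gamma^bf_B(x)^2$, so by Proposition \ref{key},
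\begin{equation}\label{param}
|\cA||\cB|\le(n+1)^2\cdot\frac{(1+y)^n}{y^{d}}\cdot\frac{(1+\gamma)^n}{\gamma^b}.
\end{equation}
If $a=n$, then $x=n$. Only the pair $(V,V)$ has this intersection size, so $|\cA||\cB|\le n+1$ and we are done. Assume that $a<n$.

a) Suppose that $d\le n-b$. Then $b<n$ and $d\le\min\{b,n-b\}\le n/2$. Hence
$$y=\frac d{n-d},\qquad\gamma=\max\left\{1,\frac b{n-b}\right\}$$
satisfy $y\le1$ and $y\gamma\le1$. By (\ref{binom}), the first fraction in (\ref{param}) is at most $(n+1)\binom nd$. The second equals $2^n\le2\binom n{\ge b}$ if $b\le n/2$, and is at most $(n+1)\binom nb$ otherwise. Thus $|\cA||\cB|\le(n+1)^4\Phi(n,M)$.

b) Suppose that $d>n-b$, that is, $2d>n-a$. Take $y=(n-a)/(n+a)$ and $\gamma=1/y$, and put $j=\lfloor(n-a)/2\rfloor$. The product of the two fractions in (\ref{param}) is
$$\frac{(1+y)^{2n}}{y^{n-a}}\le(2n+1)\binom{2n}{n-a}\le(2n+1)(n+1)\binom nj\binom n{n-a-j}.$$
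Here we used (\ref{binom}), followed by Vandermonde's identity and the log-concavity of binomial coefficients. Since $j\le d$, the interval $[a,a+j]$ lies in $M$. As $\binom n{n-a-j}=\binom n{a+j}$, we obtain $|\cA||\cB|\le2(n+1)^4\Phi(n,M)$. \qed

\subsection{The lower bound}\label{lower}

Let $[a,b]\subset M$ attain the maximum in $\Phi(n,M)$, and put $d=b-a$.

If $b\ge n/2$, take $\cA=\binom Vb$ and $\cB=\binom V{n-d}$. All cross intersection sizes lie in $[a,b]$, and $|\cA||\cB|\ge\Phi(n,M)/(n+1)$.

Now let $b<n/2$. Identify $V$ with $[1,n]$ and put $V_i=[1,2a+2i]$ for $0\le i\le d$. For any $d$-set $D$, the integer $|D\cap V_i|-i$ is nonnegative at $i=0$ and nonpositive at $i=d$. It falls by at most one when $i$ increases by one, so it vanishes for some $i$. We can therefore fix $i$ such that at least $\binom nd/(n+1)$ of the $d$-sets satisfy $|D\cap V_i|=i$. Let
$$\cA=\{A\subset V:|A\cap V_i|=a+i\},\qquad
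\cB=\{D\triangle V_i:|D|=d,\ |D\cap V_i|=i\}.$$
Each member of $\cB$ arises from $V_i$ by deleting $i$ points and adding $d-i$ points. Hence all cross intersection sizes lie in $[a,a+d]$. Since $a+i=|V_i|/2$, we have $|\cA|\ge2^n/(n+1)$, and so $|\cA||\cB|\ge\Phi(n,M)/(n+1)^2$. \qed

\section{Proof of Theorems \ref{single} and \ref{uniform}}

Theorem \ref{single} does not follow from Theorem \ref{main}, because a pair can have product about $2^n\binom nt$ with all intersections smaller than $t$. We work in one layer of $2^V$ at a time. If a noticeable fraction of the intersections exceed $t$, then Proposition \ref{key} gives a sharp bound. If not, we use an entropy argument that exploits the equality of the two families.

In Sections \ref{large} and \ref{small}, $\cA\subset\binom Vk$ is a nonempty $t$-avoiding family, where $t\ge0$ and $s=k-t$ satisfies $1\le s\le n/2$. Since $k>t$, the size $t$ is also avoided by the intersection of a member with itself. Let $X$ and $Y$ be independent uniformly random members of $\cA$, and put
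$$Z=|X\cap Y|,\qquad\theta=\Pr(Z>t),\qquad\mu_i=\Pr(i\in X)\quad(i\in V).$$
Note that $\sum_i\mu_i=k$.

\subsection{Large intersections}\label{large}

\begin{lemma}\label{down}
We have $\theta|\cA|\le(n+1)^{3/2}\binom ns$.
\end{lemma}

{\bf Proof:} Take $\rho=s/(n-s)\le1$, $\alpha=1$ and $\beta=\rho^2$. Then $K=(1+\rho)^2$ and $w([a,b])=\rho^{-2a}$. Let $N(B,x)$ be the number of $A\in\cA$ with $|A\cap B|=x$, so that $f^{\cA}_B(x)=\rho^kN(B,x)$.

If $B\in\cA$, then $N(B,t)=0$. Any run of the signature of $B$ that contains some $x>t$ therefore lies entirely above $t$, and has weight at least $\rho^{-2t}$. The numbers $N(B,x)$ with $B\in\cA$ and $t<x\le n$ add up to $\theta|\cA|^2$, so their squares add up to at least $\theta^2|\cA|^3/(n+1)$. By Proposition \ref{key},
$$\rho^{3k-2t}\,\frac{\theta^2|\cA|^3}{n+1}\le(1+\rho)^{2n}\rho^k|\cA|.$$
Thus $\theta|\cA|\le\sqrt{n+1}\,(1+\rho)^n/\rho^s$, and (\ref{binom}) completes the proof. \qed

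{\bf Proof of Theorem \ref{uniform}.} The hypotheses imply $1\le s\le n/2$. Since $Z$ never equals $t$,
$$t\le\frac{k^2}n\le\sum_i\mu_i^2=\E Z\le(1-\theta)(t-1)+\theta k=t-1+\theta(s+1).$$
Hence $\theta\ge1/(n+1)$, and Lemma \ref{down} applies. \qed

\subsection{Small intersections}\label{small}

Let $U$ be the largest element of the run of $\{|A\cap Y|:A\in\cA\}$ that contains $Z$. Define $\Delta\ge0$ by
$$|\cA|=e^{-\Delta}\,2^{nH(k/n)}.$$

\begin{lemma}\label{up}
We have $k-\E U\le\sqrt{k\Delta}+\sqrt{k\ln(n+1)/2}$.
\end{lemma}

{\bf Proof:} Identify $V$ with $[1,n]$ and sets with their indicator vectors. We reveal $X$ from left to right and $Y$ from right to left. Opposite orders were used in a similar way by Rao and Yehudayoff \cite{RY} to prove anti-concentration of inner products. Define the random variables
\begin{gather*}
p_i=\Pr(X_i=1\mid X_{<i}),\qquad q_i=\Pr(Y_i=1\mid Y_{>i}),\\
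\tilde p_i=\Pr(X_i=1\mid X_{<i},Y,Z).
\end{gather*}
All three have mean $\mu_i$, and $p_i$ is independent of $q_i$.
\medskip

{\bf Claim.} $\E U\ge\sum_i\E\min\{\tilde p_i,q_i\}$.
\medskip

{\bf Proof of Claim.} For $0\le i\le n$, let
$$L_i=\{|A\cap Y|:A\in\cA,\ A_{\le i}=X_{\le i}\},$$
and let $U_i$ be the largest element of the run of $L_i$ containing $Z$. Then $U=U_0\ge U_1\ge\dots\ge U_n=Z$. These are integers, so
\begin{equation}\label{drops}
\E U\ge\sum_{i=1}^n\bigl(\E X_iY_i+\Pr(U_{i-1}>U_i)\bigr).
\end{equation}

Fix $i$ and condition on the values of $X_{<i}$ and $Y_{>i}$. Now $q=q_i$ is a constant, and $X,Y$ are still independent. The sum $W=\sum_{j>i}X_jY_j$ depends only on $X$, and $C=\sum_{j<i}X_jY_j$ depends only on $Y$. Put
$$f(x)=\Pr(X_i=0,\ W=x),\qquad g(x)=\Pr(X_i=1,\ W=x).$$
Then $L_{i-1}-C$ is the union of $\supp f$ and $(\supp g)+Y_i$. The set $L_i-C$ is the first of these if $X_i=0$, and the second if $X_i=1$.

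Fix $\eps\in\{0,1\}$, and consider any $x$ with $f(x)g(x-\eps)>0$. Let $I=I_f(x)$ and $J=I_g(x-\eps)$. Both $I\cup J$ and $I\cup(J+1)$ are intervals. Consequently $U_{i-1}>U_i$ holds on the event
\begin{align*}
\{X_i=1,\ Y_i=0,\ W=x-\eps\}&\qquad\hbox{if }\max I>\max J,\\
\{X_i=0,\ Y_i=1,\ W=x\}&\qquad\hbox{if }\max I\le\max J.
\end{align*}
These events have probabilities $(1-q)g(x-\eps)$ and $qf(x)$ respectively. On both of them $W+\eps X_i=x$, so the events selected for different $x$ are disjoint. Thus
$$\Pr(U_{i-1}>U_i)\ge\sum_x\min\{(1-q)g(x-\eps),\ qf(x)\}.$$
Adding $\E X_iY_i=\sum_xq\,g(x-\eps)$ gives, for both values of $\eps$,
\begin{equation}\label{step}
\E X_iY_i+\Pr(U_{i-1}>U_i)\ge\sum_x\min\bigl\{g(x-\eps),\ q\,(f(x)+g(x-\eps))\bigr\}.
\end{equation}

Given any value of $Y$ with $Y_i=\eps$, the event $Z-C=x$ has probability $f(x)+g(x-\eps)$. On this event, $\tilde p_i=g(x-\eps)/(f(x)+g(x-\eps))$. The right side of (\ref{step}) is therefore the expectation of $\min\{\tilde p_i,q\}$ given this value of $Y$. Averaging over $Y$ shows that the left side is at least $\E\min\{\tilde p_i,q\}$. Now remove the conditioning on $X_{<i},Y_{>i}$ and substitute into (\ref{drops}). \qed

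Since $\min\{x,y\}=(x+y-|x-y|)/2$, the Claim implies
\begin{equation}\label{split}
k-\E U\le\frac12\sum_i\E|\tilde p_i-p_i|+\frac12\sum_i\E|p_i-q_i|.
\end{equation}
We estimate the two sums by entropy. Let $\Ent$ denote Shannon entropy with natural logarithms, and let $D(x\|y)=x\ln\frac xy+(1-x)\ln\frac{1-x}{1-y}$. As in a standard proof of Pinsker's inequality, we use
\begin{equation}\label{pinsker}
D(x\|y)\ge x\ln\frac xy-x+y\ge\frac{3(x-y)^2}{2(x+2y)},
\end{equation}
where $0/0=0$. The first inequality follows from $\ln z\ge1-1/z$. The second holds because $(2z+4)(z\ln z-z+1)-3(z-1)^2$ is convex and has a double zero at $z=1$.

By the chain rule and the independence of $X$ and $Y$,
$$\sum_i\E D(\tilde p_i\|p_i)=\Ent(X)-\Ent(X\mid Y,Z)\le\Ent(Z)\le\ln(n+1).$$
The Cauchy--Schwarz inequality and (\ref{pinsker}) then give
\begin{equation}\label{first}
\Bigl(\sum_i\E|\tilde p_i-p_i|\Bigr)^2\le\sum_i\E\frac{\tilde p_i+2p_i}3\cdot\sum_i\E\frac{3(\tilde p_i-p_i)^2}{\tilde p_i+2p_i}\le2k\ln(n+1).
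\end{equation}

For the second sum in (\ref{split}), indices with $\mu_i=0$ contribute nothing. For any other $i$, put
$$\xi=\frac{p_i+2\mu_i}{3\mu_i},\qquad\zeta=\frac{q_i+2\mu_i}{3\mu_i}.$$
These variables are positive and independent, and both have mean one. Hence
$$(\E|\xi-\zeta|)^2\le\E(\xi\zeta)\cdot\E\frac{(\xi-\zeta)^2}{\xi\zeta}
=\E\frac1\xi+\E\frac1\zeta-2=\E\frac{(\xi-1)^2}\xi+\E\frac{(\zeta-1)^2}\zeta.$$
Multiplying by $9\mu_i^2$ and using (\ref{pinsker}), we obtain
$$(\E|p_i-q_i|)^2\le2\mu_i\bigl(\E D(p_i\|\mu_i)+\E D(q_i\|\mu_i)\bigr).$$
The chain rule, applied in each of the two orders, and the concavity of $H$ give
$$\sum_i\E D(p_i\|\mu_i)=\sum_i\E D(q_i\|\mu_i)=\sum_i\Ent(X_i)-\ln|\cA|\le\Delta.$$
By the Cauchy--Schwarz inequality once more, $\sum_i\E|p_i-q_i|\le2\sqrt{k\Delta}$. Substituting this and (\ref{first}) into (\ref{split}) proves the lemma. \qed

Lemmas \ref{down} and \ref{up} combine into a bound that does not involve $\theta$.

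\begin{proposition}\label{layer}
Let $\cA\subset\binom Vk$ be $t$-avoiding, where $t\ge0$ and $1\le s=k-t\le n/2$. Then
$$|\cA|\le(n+1)^{51}\max\left\{\binom ns,\ e^{-0.99s^2/k}\binom nk\right\}.$$
\end{proposition}

{\bf Proof:} If $\theta\ge1/(s+1)$, use Lemma \ref{down}. Suppose that $\theta<1/(s+1)$. We always have $U\le k$, and $Z<t$ implies $U\le t-1$. Hence $\E U\le t-1+\theta(s+1)<t$. By Lemma \ref{up} and the inequality $(x+y)^2\le x^2/0.99+y^2/0.01$,
$$\frac{s^2}k\le\left(\sqrt\Delta+\sqrt{\ln(n+1)/2}\right)^2\le\frac\Delta{0.99}+50\ln(n+1).$$
So $\Delta\ge0.99s^2/k-50\ln(n+1)$. The result follows because $|\cA|\le(n+1)e^{-\Delta}\binom nk$. \qed

\subsection{Summing over the layers}

{\bf Proof of Theorem \ref{single}.} Let $N$ be the maximum in the statement, and put $\cA_k=\cA\cap\binom Vk$. It suffices to show that, for every $k$,
\begin{equation}\label{goal}
|\cA_k|\le2(n+1)^{51}N.
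\end{equation}
If $k\le t$ or $2k\ge n+t$, then already $\binom nk\le N$. So we may assume that
$$s=k-t\qquad\hbox{and}\qquad r=n-2k+t$$
are positive. Put $h=\lfloor r/2\rfloor$. Then $n=t+2s+r$ and $\lfloor(n-t)/2\rfloor=s+h$. Define
$$m=\lceil\sqrt2\,s\rceil,\qquad
T=\prod_{i=1}^s\frac{s+h+i}{s+r+i}=\frac{(2s+h)!\,(s+r)!}{(s+h)!\,(2s+r)!},$$
and note that $s<m\le2s$.
\medskip

{\bf Claim.} The following inequalities hold:
$$\hbox{a) }\ T\binom nk\le N,\qquad
\hbox{b) }\ e^{-0.99s^2/m}\le2T,$$
$$\hbox{c) }\ \binom{m+s+r}s\le2T\binom{m+s+r}m.$$

{\bf Proof of Claim.} a) If $t\ge s+h$, then
$$\binom nt\Big/\binom nk=\prod_{i=1}^s\frac{t+i}{s+r+i}\ge T.$$
If $t<s+h$, consider instead
$$\binom n{s+h}\Big/\binom nk=\frac{(t+s)!\,(s+r)!}{(s+h)!\,(t+s+r-h)!}.$$
For fixed $s$ and $r$, the right side decreases in $t$ and equals $T$ at $t=s+h$. So it is at least $T$.

b) Every factor in the product defining $T$ is at least $1/2$, so $T\ge2^{-s}$. Also $s^2/m\ge s^2/(\sqrt2s+1)\ge s/\sqrt2-1/2$. Since $0.99/\sqrt2>0.7>\ln2$ and $e^{1/2}<2$, the inequality follows.

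c) Direct cancellation gives
$$R:=\frac{\binom{m+s+r}s}{T\binom{m+s+r}m}=\prod_{i=1}^r\frac{2s+i}{m+i}\ \prod_{j=1}^h\frac{s+j}{2s+j}.$$
The ratios $(2s+i)/(m+i)$ lie between $1$ and $2$ and are nonincreasing in $i$. As $r\le2h+1$ and $m\ge\sqrt2s$, grouping the indices $i=2j$ and $i=2j+1$ yields
$$R\le2\prod_{j=1}^h\frac{4(s+j)^3}{(\sqrt2s+2j)^2(2s+j)}.$$
Each factor in this product is at most one, because
$$(\sqrt2s+2j)^2(2s+j)-4(s+j)^3=(8\sqrt2-10)s^2j+(4\sqrt2-4)sj^2\ge0.$$
Thus $R\le2$. \qed

Suppose first that $k\le m$. We have $\binom ns\le\binom n{s+h}\le N$. By a) and b), we also have $e^{-0.99s^2/k}\binom nk\le2N$. Hence Proposition \ref{layer} gives (\ref{goal}).

Now suppose that $k>m$. We reduce the uniformity by the usual averaging over links. There is a set $S$ of size $k-m$ such that
$$\cA'=\{A\setminus S:S\subset A\in\cA_k\}$$
is at least as dense in $\binom{V\setminus S}m$ as $\cA_k$ is in $\binom Vk$. The family $\cA'$ is $(m-s)$-avoiding, and its ground set has $m+s+r\ge2s$ points. By Proposition \ref{layer}, together with b) and c),
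$$\frac{|\cA_k|}{\binom nk}\le\frac{|\cA'|}{\binom{m+s+r}m}\le2(n+1)^{51}\,T.$$
By a), this again gives (\ref{goal}). Summing over the $n+1$ values of $k$, we conclude that $|\cA|\le2(n+1)^{52}N\le(n+1)^{53}N$. \qed

\end{document}
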